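\documentclass[a4paper,11pt,reqno]{amsart}

\usepackage[margin=20mm,includehead,includefoot]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype}
\usepackage{mathtools,amssymb,amsthm,amsmath}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\eps}{\varepsilon}
\newcommand{\eu}{\mathrm{e}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\tU}{\widetilde{U}}

\title{Perfect matchings of the middle levels extend to Hamilton cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that for all large~$n$, every perfect matching between the middle two levels of the $(2n+1)$-dimensional hypercube is contained in a Hamilton cycle through these two levels.
The number of such cycles is $((1+o(1))n/\eu)^{\binom{2n+1}{n}}$, regardless of the matching.
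\end{abstract}

\maketitle

The vertices of the \emph{middle levels graph $M_n=(V,E)$} are the bitstrings of length~$2n+1$ in which the number of 1s is~$n$ or~$n+1$.
Two of them are adjacent if they differ in one position, called the \emph{direction} of the edge.
We write $A$ and~$B$ for the lower and the upper level, both of size $N:=\binom{2n+1}{n}$.

\begin{theorem}
\label{thm:main}
For all sufficiently large~$n$, every perfect matching of~$M_n$ is contained in a Hamilton cycle of~$M_n$.
Moreover, it is contained in $((1+o(1))n/\eu)^N$ Hamilton cycles, where the error term is uniform over all perfect matchings.
\end{theorem}

Theorem~\ref{thm:main} strengthens, for large~$n$, the \emph{middle levels theorem} of M\"utze~\cite{M16}, which says that $M_n$ is Hamiltonian.
Early attacks on that problem looked for two perfect matchings whose union is a single cycle~\cite{DSW88,KT88}.
The short proofs in~\cite{GMN18,M24} start from two particular perfect matchings and modify their union along 6-cycles.
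Theorem~\ref{thm:main} shows that one of the two matchings can be prescribed arbitrarily.
For the entire hypercube, this extension property was conjectured by Kreweras and proved by Fink~\cite{F07}, whose induction splits the cube into two smaller cubes and starts from a 4-cycle.
The graph~$M_n$ has no such splitting and no 4-cycles, and we are not aware of an earlier result on extending arbitrary perfect matchings in it.

Like Fink, we prove a statement in which the prescribed pairs need not be edges.
A \emph{pairing} is a partition~$P$ of~$V$ into \emph{pairs}, each with one vertex in~$A$ and one in~$B$.
Let $E_i$ be the set of edges of direction~$i$.
A set $F\subseteq E$ is \emph{$(\Delta,\gamma)$-light} if it has maximum degree at most~$\Delta$ and $|F\cap E_i|\leq\gamma|E_i|$ for all~$i$.

\begin{theorem}
\label{thm:pairing}
For all $\Delta\geq 1$ and $0<\zeta<1$ there are $\gamma>0$ and~$n_0$ such that the following holds for $n\geq n_0$.
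Let $P$ be a pairing, and let $F$ be a $(\Delta,\gamma)$-light set with $P\cap E\subseteq F$.
Then there are at least $((1-\zeta)n/\eu)^N$ perfect matchings $R\subseteq E\setminus F$ for which $P\cup R$ is a single cycle through all vertices.
\end{theorem}

Comparing the numbers of vertices in~$B$ and in~$A$ whose $i$th bit is~1, we see that every perfect matching~$P$ of~$M_n$ satisfies
\begin{equation}
\label{eq:quota}
|P\cap E_i|=\tbinom{2n}{n}-\tbinom{2n}{n-1}=|E_i|/(n+1).
\end{equation}
Thus Theorem~\ref{thm:pairing} with $F=P$ gives the lower bound in Theorem~\ref{thm:main}.
The upper bound follows from Br\`egman's theorem~\cite{B73}, by which an $r$-regular bipartite graph on $2N$ vertices has at most $(r!)^{N/r}$ perfect matchings.

We mention three further consequences for large~$n$.
For any $a\in A$ and $b\in B$, every perfect matching of $M_n-a-b$ extends to a Hamilton path from~$a$ to~$b$ (add the pair $\{a,b\}$); the existence of some such path was shown in~\cite{GMM23}.
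Any fixed number of disjoint perfect matchings extend to edge-disjoint Hamilton cycles (extend them one at a time, putting all other matchings into~$F$).
Lastly, $M_n$ has $((1+o(1))n/\eu)^N$ perfect matchings by~\cite{B73,E81,F81}, so it has $((1+o(1))n/\eu)^{2N}$ Hamilton cycles, compared to the lower bound $\frac14 2^{2^{\lfloor(n+1)/4\rfloor}}$ from~\cite{M16}.

Theorem~\ref{thm:main} is false for $n=2$.
Our proof needs $n$ to be very large, and it does not decide the values $3\leq n<n_0$.
The theorem also fails for matchings that are not perfect, even if they lie in a cycle factor, and the condition on directions in Theorem~\ref{thm:pairing} cannot be omitted.
The counterexamples are given after the proof.

\vspace{2mm}
\textit{Proof of Theorem~\ref{thm:pairing}.}
We reserve many short cycles, called switches, and connect them by paths that alternate with~$P$.
We then match the remaining vertices without closing any cycle.
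The connections guarantee that, however this is done, the switches can be set so that a single cycle results.
This plan follows the absorbing method of R\"odl, Ruci\'nski and Szemer\'edi~\cite{RRS06}.
Joining cycles along 6-cycles and 8-cycles is the technique of~\cite{GMN18,MNW21,M24}.

We choose $\eps>0$ small in terms of~$\zeta$, then $\gamma$ small in terms of~$\eps$ and~$\Delta$, and then $n$ large.
The constants hidden in~$O(\eps)$ are absolute, while all other asymptotic notation refers to $n\to\infty$ with $\Delta,\eps,\gamma$ fixed.
We define $d:=n+1$, $k:=100$ and $G:=(V,E\setminus F)$.
Note that neighbors in~$G$ belong to different pairs.
Let $T$ be the adjacency matrix of~$M_n$ divided by~$d$, and let $\sigma$ be $+1$ on~$A$ and $-1$ on~$B$.
We write $\partial_H U$ for the set of edges of a graph~$H$ with exactly one end in~$U$, and $\partial U:=\partial_{M_n}U$.
A set of vertices is \emph{$\eta$-sparse} if every vertex of~$M_n$ has at most $\eta d$ neighbors in it.

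We refer to the 6-cycles of~$M_n$ as \emph{hexagons}.
In set notation, the hexagons through an edge~$ab$ with $b=a+i$ are the cycles $(a,u,u',w',w,b)$ with $u=a+j$, $u'=u-l$, $w'=u'+i$ and $w=b-l$, where $j\notin b$ and $l\in a$.
We call $(u,u',w',w)$ a \emph{far path} of~$ab$, and we say that $u'w'$ is \emph{opposite} to~$ab$.
Every path with three edges lies on exactly one hexagon, every edge lies on $n^2$ hexagons and on $3n^2$ far paths, and every vertex lies on $dn^2/2$ hexagons.
The $n^2$ edges opposite to~$ab$ are disjoint and have the same direction as~$ab$.

Besides the inequalities of Chernoff and McDiarmid, we use the following two probabilistic tools; see~\cite{MR02}.
The first is Talagrand's inequality.
Suppose that a count~$X$ depends on independent variables, that it changes by~$O(1)$ if one variable is changed, and that each counted object is certified by $O(1)$ variables.
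If $\Ex X\leq m$ and $m$ is large, then $|X-\Ex X|\leq m^{2/3}$ except with probability $\exp(-\Omega(m^{1/3}))$.

The second is the Lov\'asz local lemma, together with~\cite[Theorem~1.1]{HSS11}.
Consider bad events with probabilities $\pi_1,\pi_2,\ldots$, each determined by at most $m$ out of finitely many independent variables.
Suppose that for each variable, the probabilities of the events involving it sum to at most $1/(8m)$.
Then with probability at least $\prod_i(1-2\pi_i)$ no bad event occurs, and conditioning on this increases the expectation of a nonnegative function of $r$ of the variables by a factor of at most~$2^r$.
We call a family of requirements \emph{local} if each of them fails with probability at most $\exp(-n^{\Omega(1)})$ and involves $n^{O(1)}$ variables, and each variable is involved in $n^{O(1)}$ of them.
Thus local requirements can be met simultaneously, and if there are at most $N$ variables, this happens with probability~$\eu^{-o(N)}$.

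\medskip
The \textbf{first step} is to describe how the switches should be connected.
Let $h_0$ be an 8-cycle and let $h_1,\ldots,h_m$ be hexagons, all vertex-disjoint.
These cycles are the \emph{switches}, and the two perfect matchings of a switch are its \emph{states}.
Let $R'\subseteq E$ be a perfect matching of the remaining vertices such that $P\cup R'$ has no cycle, where a common edge counts as a cycle.
Then $P\cup R'$ consists of paths, each joining a vertex of~$B$ on a switch to a vertex of~$A$ on a switch.
We direct these paths from their end in~$B$ to their end in~$A$.

\begin{lemma}
\label{lem:switch}
Suppose that all four paths starting at~$h_0$ end at hexagons, and that for $1\leq i<m$ at least two of the three paths starting at~$h_i$ end at hexagons~$h_j$ with $j>i$.
Then the switches have states that complete $P\cup R'$ to a single cycle.
\end{lemma}

\begin{proof}
Any choice of states completes~$R'$ to a perfect matching~$R$.
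The cycles of $P\cup R$ correspond to those of the permutation of~$A$ that follows first~$R$ and then~$P$.
Changing the state of a hexagon multiplies this permutation by a 3-cycle, and changing the state of~$h_0$ multiplies it by a 4-cycle.
So we can fix the state of~$h_0$ such that the number of cycles is odd for all states of the hexagons.
Adding this state to $P\cup R'$ closes no cycle.

We now treat $h_1,\ldots,h_{m-1}$ in this order.
When we reach~$h_i$, two of the paths starting there still end at later hexagons.
Hence at most one path of the current graph has both ends on~$h_i$, and a state closes a cycle only if it matches these two ends.
The two states are disjoint, so we can add one that closes no cycle.
In the end, three paths from~$h_m$ to~$h_m$ cover all vertices.
The states of~$h_m$ induce two different permutations of these paths, each with one or three cycles.
At most one of them is the identity, so one of them has a single cycle.
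\end{proof}

Each hexagon offers three ends to earlier switches, but it needs only two ends at later ones.
This slack will allow the density of the hexagons to decrease geometrically.

\medskip
The \textbf{second step} is to collect some facts about cuts and walks in~$M_n$.
The edges of one direction form a matching whose removal disconnects~$M_n$.
The next lemma shows that light sets are far from doing this.
Its proof uses the method of Kahn, Kalai and Linial~\cite{KKL88}.

\begin{lemma}
\label{lem:cuts}
Every $U\subseteq V$ satisfies $|\partial U|\geq\frac12\min\{|U|,|V\setminus U|\}$.
Moreover, for all $\Delta',\eta>0$ there is $\gamma'>0$ such that for large~$n$, every $(\Delta',\gamma')$-light set~$F'$ satisfies $|F'\cap\partial U|\leq\eta|\partial U|$ for all $U\subseteq V$.
\end{lemma}

\begin{proof}
Every function on~$A$ or on~$B$ is given by a multilinear polynomial~$f$ of degree at most~$n$ whose partial derivatives sum to zero~\cite[Theorem~4.1]{F16}.
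If such an~$f$ is homogeneous of degree~$j$, then by Euler's identity its values at the neighbors of any $v\in V$ sum to $(d-j)f(v)$.
So $f$ and~$\sigma f$ are eigenfunctions of the Laplacian of~$M_n$ with eigenvalues $j$ and~$2d-j$, and these functions span~$\mathbb{R}^V$.
In particular, the second smallest eigenvalue is~1, which gives the first claim.

For $X\subseteq E$ we define $\mathcal{E}_X(f):=\sum_{ab\in X}(f(a)-f(b))^2$.
Let $r:=\lceil 8\Delta'/\eta\rceil$, and write $\one_U=f+f'$, where $f$ is the projection onto the eigenspaces with eigenvalues at most~$r$.
Then $\mathcal{E}_{F'}(f')\leq 2\Delta'\|f'\|_2^2\leq\frac{\eta}{4}\mathcal{E}_E(f')$.
The differences of~$f$ along the edges of~$E_i$ form a polynomial~$f_i$ of degree at most~$r$ on the middle level of the $2n$-dimensional hypercube.
For the uniform distribution on that level, every such polynomial satisfies $\Ex f_i^4\leq C_r(\Ex f_i^2)^2$, where $C_r$ depends only on~$r$.
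This is the hypercontractive inequality that follows from~\cite{LY98}; see~\cite[Section~3]{KK19}.
By Cauchy--Schwarz we get $\mathcal{E}_{F'\cap E_i}(f)\leq\sqrt{C_r\gamma'}\,\mathcal{E}_{E_i}(f)$.
For small~$\gamma'$ it follows that
\[
|F'\cap\partial U|\leq 2\mathcal{E}_{F'}(f)+2\mathcal{E}_{F'}(f')\leq\eta\big(\mathcal{E}_E(f)+\mathcal{E}_E(f')\big)=\eta|\partial U|. \qedhere
\]
\end{proof}

\begin{lemma}
\label{lem:spread}
Fix $c>0$ and $s\geq1$.
Let $S_1,\ldots,S_s$ be matrices with entries in $[0,n^{-c}]$ and with row and column sums at most~2.
Suppose that the rows of each~$S_i$ can be identified with distinct vertices, and likewise its columns, so that all nonzero entries correspond to edges of~$M_n$.
Then all entries of $S_1\cdots S_s$ are at most~$n^{-cs/3}$.
In particular, all entries of~$T^k$ are at most~$n^{-33}$.
\end{lemma}

\begin{proof}
To compute one row of the product, we need at most $d^s$ rows and columns of each~$S_i$.
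A subgraph of a hypercube on $m$ vertices has a vertex of degree at most $\log_2m$, so its edges can be oriented with out-degrees at most $\log_2m$.
Hence the relevant submatrix of~$S_i$ is the sum of a nonnegative matrix with $O(\log n)$ nonzero entries per row and one with $O(\log n)$ nonzero entries per column.
The squared operator norm of a nonnegative matrix is at most the product of its largest row sum and its largest column sum.
So each of the $s$ submatrices has norm $O(\sqrt{n^{-c}\log n})\leq n^{-c/3}$.
\end{proof}

We call a function $\varphi:V\to\mathbb{R}$ \emph{$\eta$-small} if $\varphi(U):=\sum_{v\in U}\varphi(v)$ satisfies $|\varphi(U)|\leq\eta|\partial U|/d$ for all $U\subseteq V$.
This implies $\varphi(V)=0$ and $\|\varphi\|_\infty\leq\eta$.

\begin{lemma}
\label{lem:small}
If $\varphi(V)=0$, $\|\varphi\|_\infty\leq\eta$ and $\|T^k\varphi\|_\infty\leq\eta/d$, then $\varphi$ is $(2k+2)\eta$-small.
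\end{lemma}

\begin{proof}
We may assume that $|U|\leq N$.
We have $\|\one_U-T\one_U\|_1=2|\partial U|/d$ and hence $\|\one_U-T^k\one_U\|_1\leq 2k|\partial U|/d$.
Moreover, $|\langle\varphi,T^k\one_U\rangle|\leq\eta|U|/d\leq2\eta|\partial U|/d$ by Lemma~\ref{lem:cuts}.
\end{proof}

\medskip
The \textbf{third step} is a method for finding fractional perfect matchings in subgraphs~$H$ of~$M_n$.
Given weights~$y$ on the edges of~$H$, we write $y(v)$ for the total weight at a vertex~$v$.
The \emph{defect} of~$y$ is the function that equals $\sigma(v)(1-y(v))$ on~$V(H)$ and~0 elsewhere.
It sums to zero if $H$ has equally many vertices in~$A$ and~$B$.
A \emph{fractional perfect matching} is a nonnegative weighting with defect~0.
We say that $H$ is \emph{$\kappa$-robust} if for every $U\subseteq V(H)$ there is a set $\tU\subseteq V$ with
\[
|\partial\tU|+d\,|(U\triangle\tU)\cap V(H)|\leq\kappa|\partial_HU|.
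\]

\begin{lemma}
\label{lem:robust}
Let $H$ be $\kappa$-robust.
\begin{enumerate}
\item[(a)] Weights on~$H$ with an $\eta$-small defect can be changed by at most $\kappa\eta/d$ each so that the defect becomes~0.
\item[(b)] If $H\subseteq H'\subseteq M_n$, and every vertex in $V(H')\setminus V(H)$ is adjacent in~$H'$ to at least $cd$ vertices of~$H$, then $H'$ is $(\kappa+(\kappa+1)/c)$-robust.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The defect~$\varphi$ satisfies $|\varphi(U)|\leq|\varphi(\tU)|+\eta|(U\triangle\tU)\cap V(H)|\leq\kappa\eta|\partial_HU|/d$ for all $U\subseteq V(H)$.
By the max-flow min-cut theorem, there is a flow in~$H$ with capacities $\kappa\eta/d$ and net outflow~$\varphi(v)$ at each vertex~$v$.
Add to the weight of every edge the signed flow along it from~$A$ to~$B$.

(b) Given $U\subseteq V(H')$, take the set~$\tU$ that belongs to $U\cap V(H)$.
Consider a vertex of $(U\triangle\tU)\cap V(H')$ outside of~$H$.
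Each of its edges to~$H$ lies in $\partial_{H'}U$ or in~$\partial\tU$, or it ends in $(U\triangle\tU)\cap V(H)$.
So there are at most $(\kappa+1)|\partial_{H'}U|/(cd)$ such vertices.
\end{proof}

In the next two lemmas we have $c=1/100$ or $c=\eps/2$.
An edge of~$M_n$ is \emph{$c$-bad} if more than $c^3n^2$ of its opposite edges lie in~$F$.
A set $W\subseteq V$ is \emph{$c$-rich} if it has the following two properties:
\begin{itemize}
\item Every vertex of~$V$ is adjacent in~$G$ to at least $cd$ vertices of~$W$.
\item Let $ab\in E$ be an edge that is not $c$-bad, and let $X,X'\subseteq V\setminus\{a,b\}$ be sets of at least $cd/3$ neighbors of~$a$ and~$b$, respectively.
Then at least $c^5d^2$ far paths of~$ab$ from~$X$ to~$X'$ lie in~$G$ and have both inner vertices in~$W$.
\end{itemize}

\begin{lemma}
\label{lem:rich}
If $W$ is $c$-rich, then $G[W]$ is $10c^{-5}$-robust.
\end{lemma}

\begin{proof}
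Let $H:=G[W]$ and $U\subseteq W$.
We put a vertex into~$\tU$ if at least half of its $G$-neighbors in~$W$ lie in~$U$.
Every vertex of $(U\triangle\tU)\cap W$ meets at least $cd/2$ edges of~$\partial_HU$, so $d\,|(U\triangle\tU)\cap W|\leq4|\partial_HU|/c$.
Every edge of~$\partial\tU$ that is not $c$-bad has at least $c^5d^2$ far paths in~$H$ between $U$ and $W\setminus U$.
As each edge of~$\partial_HU$ lies on $3n^2$ far paths, there are at most $3c^{-5}|\partial_HU|$ such edges.

It remains to show that at most half of the edges of~$\partial\tU$ are $c$-bad.
An edge that is opposite to an edge at~$v$ is opposite to only one of them, and it meets one of the $dn$ vertices in distance~2 from~$v$.
Hence $v$ meets at most $\Delta dn/(c^3n^2)\leq 2\Delta/c^3$ edges that are $c$-bad.
By double counting, $E_i$ contains at most $|F\cap E_i|/c^3$ of them.
So the $c$-bad edges form a $(2\Delta/c^3,\gamma/c^3)$-light set, and Lemma~\ref{lem:cuts} applies.
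\end{proof}

We will twice assign independent random \emph{labels}~$\xi_p$ to the pairs $p\in P$.
For $v\in p$ we write $\xi_v:=\xi_p$.

\begin{lemma}
\label{lem:random}
\begin{enumerate}
\item[(a)] Let $c=1/100$ and $Z$ be $2\eps$-sparse, or let $c=\eps/2$ and $Z=\emptyset$.
Then $V\setminus Z$ is $c$-rich.
If a random set~$W$ contains each $v\notin Z$ with probability at least~$2c$, depending only on~$\xi_v$, then there are local requirements which ensure that $W$ is $c$-rich.
\item[(b)] Let $W$ be a random set with $|W\cap A|=|W\cap B|$ such that $\xi_v$ determines whether $v\in W$.
Let every edge~$uv$ of~$G$ have a weight $y(uv)\in[0,n^{-0.9}]$ determined by~$\xi_u$ and~$\xi_v$, and suppose that $\Ex(y(v)\mid\xi_v)=\one_W(v)$ for all $v\in V$.
Then there are local requirements which ensure that the defect of~$y$ on~$G[W]$ is $n^{-1/4}$-small.
\end{enumerate}
\end{lemma}

\begin{proof}
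(a) The condition on degrees is clear for $V\setminus Z$, and for~$W$ it follows from Chernoff's inequality.
There are at least $c^2d^2/9$ far paths from~$X$ to~$X'$.
At most $c^3n^2+2\Delta d$ of them use an edge of~$F$.
At most $4\eps d^2$ have an inner vertex in~$Z$, and none do if $Z=\emptyset$.
In both cases at least $c^2d^2/12$ paths remain, so $V\setminus Z$ is $c$-rich.
The expected number of remaining paths with both inner vertices in~$W$ is at least $c^4d^2/3$.
This number depends on at most $2n^2$ labels, each of which affects it by at most~2.
So it is below $c^5d^2$ with probability $\exp(-\Omega(n^2))$, and we sum over the at most $4^n$ choices of~$X$ and~$X'$.

(b) The defect is $\varphi(v)=\sigma(v)(\one_W(v)-y(v))$, and it has mean zero.
Given~$\xi_v$, the weights at~$v$ are independent, so $|\varphi(v)|\leq n^{-0.3}$ except with probability $\exp(-\Omega(n^{0.3}))$.
Changing~$\xi_p$ changes $(T^k\varphi)(v)$ by at most $n^{0.2}\sum_{u\in p}(T^k+T^{k+1})(v,u)$.
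By Lemma~\ref{lem:spread}, the squares of these bounds sum to at most~$n^{-32}$.
So $|(T^k\varphi)(v)|\leq n^{-2}$ except with probability at most~$\eu^{-n}$.
Now apply Lemma~\ref{lem:small}.
\end{proof}

The next lemma lets us delete the switches and their connections from~$G$.

\begin{lemma}
\label{lem:delete}
Let $R_1,R_2\subseteq E$ be matchings that cover disjoint sets $Z_1,Z_2$ whose union~$Z$ is $2\eps$-sparse.
Suppose that every edge of~$M_n$ is opposite to at most $\eps n$ edges of~$R_1$, and that $\|T^k\one_{Z_2}\|_\infty\leq n^{-2}$.
Then $G-Z$ has a fractional perfect matching in which all weights are $(1\pm O(\eps))/d$.
\end{lemma}

\begin{proof}
Let $\varphi$, $\varphi_1$ and~$\varphi_2$ be the defects of the constant weight~$1/d$ on $G-Z$, $M_n-Z_1$ and $M_n-Z$, respectively.
By Lemmas~\ref{lem:rich} and~\ref{lem:random}(a), the graph $G-Z$ is $\kappa$-robust for an absolute constant~$\kappa$.
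By Lemma~\ref{lem:robust}(a), it suffices to show that $\varphi$ is $O(\eps)$-small.
We have $|(\varphi-\varphi_2)(U)|\leq|F\cap\partial U|/d$, so $\varphi-\varphi_2$ is $\eps$-small by Lemma~\ref{lem:cuts}.
The function $\varphi_2-\varphi_1$ sums to zero, and its absolute value is bounded both by~$2\eps$ and by $\one_{Z_2}+T\one_{Z_2}$.
So it is $O(\eps)$-small by Lemma~\ref{lem:small}.

It remains to consider~$\varphi_1$.
Let $U\subseteq V$ and $f:=T\one_U$, and let $E'$ be the set of edges of~$M_n$ that meet~$Z_1$.
Then $\varphi_1(U)$ differs by at most $2\eps\|\one_U-f\|_1=4\eps|\partial U|/d$ from
\[
\langle\varphi_1,f\rangle=\frac1d\sum_{ab\in E'}\big(f(a)-f(b)\big)-\sum_{ab\in R_1}\big(f(a)-f(b)\big),
\]
where $a$ always denotes the end in~$A$.
Let $m(ab)$ be the number of edges of~$\partial U$ on the far paths of~$ab$, counted with multiplicity.
The far paths join each of the $n$ other neighbors of~$a$ to each of the $n$ other neighbors of~$b$, so
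\[
|f(a)-f(b)|\leq\big(\one_{\partial U}(ab)+m(ab)/n\big)/d.
\]
Within one hexagon, the relation of one edge lying on the far path of another is symmetric.
At most $8\eps dn$ far paths of any edge meet~$Z_1$, so $\sum_{ab\in E'}m(ab)\leq24\eps dn|\partial U|$.
On the far paths of any edge, edges of~$R_1$ occur at most $\eps n$ times in the middle and at most $4\eps d$ times at an end, so $\sum_{ab\in R_1}m(ab)\leq5\eps d|\partial U|$.
Finally, $R_1$ is $(1,\eps/n)$-light by double counting, so $|R_1\cap\partial U|\leq\eps|\partial U|$ by Lemma~\ref{lem:cuts}.
Together these bounds give $|\langle\varphi_1,f\rangle|=O(\eps)|\partial U|/d$.
\end{proof}

\medskip
The \textbf{fourth step} is to choose the switches and to set aside pairs for connecting them.
For $p\in P$ let $p^+\in A$ and $p^-\in B$ be its two vertices.
We regard~$P$ as the vertex set of a digraph with an \emph{arc} from~$p$ to~$q$ for every edge $p^+q^-$ of~$G$.
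In- and out-neighbors refer to this digraph.

We begin with a \emph{reservoir} $C\subseteq P$, which contains each pair independently with probability~$\eps$.
Let $W$ be the union of its pairs.
Take the fractional perfect matching of~$G$ given by Lemma~\ref{lem:delete} for $R_1=R_2=\emptyset$, restrict it to~$G[W]$, and divide it by~$\eps$.
By Lemma~\ref{lem:random} and Chernoff's inequality, we can fix~$C$ such that these weights have an $n^{-1/4}$-small defect and $W$ is $\eps/2$-rich and $1.5\eps$-sparse.
Lemmas~\ref{lem:rich} and~\ref{lem:robust}(a) then give a fractional perfect matching of~$G[W]$ with all weights $(1\pm O(\eps))/(\eps d)$.
We view it as a doubly stochastic matrix~$S$ indexed by~$C$, where $S(p,q)$ is the weight of~$p^+q^-$.

The graph $G[W]$ is $O(1)$-robust, so Lemma~\ref{lem:cuts} gives $\min\{|U|,|W\setminus U|\}=O(|\partial_{G[W]}U|)$ for all $U\subseteq W$.
Hence the weighted graph has conductance $\Omega(1/n)$.
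By Cheeger's inequality, its second eigenvalue is $1-\Omega(n^{-2})$, and this is also the second singular value of~$S$.
Let $L:=n^4$.
Using $|C|\leq4^n$ and Lemma~\ref{lem:spread}, we obtain for all $p,q\in C$ that
\begin{equation}
\label{eq:mix}
S^k(p,q)\leq n^{-33},\qquad S^i(p,q)=(1+o(1))/|C|\quad\text{for all }i\geq L.
\end{equation}

Next we fix an 8-cycle~$h_0$ in~$G$ that avoids~$W$ and meets eight different pairs.
To find it, take the 8-cycle obtained by adding $1,12,2,23,3,34,4,41$ to a fixed $(n-1)$-set avoiding $1,\ldots,4$, and permute the coordinates randomly.
The result is unsuitable only with probability $O(\eps)+o(1)$.

Let $P'$ be the set of pairs outside of~$C$ that do not meet~$h_0$.
A hexagon is \emph{admissible} if it lies in~$G$ and its vertices belong to six different pairs of~$P'$.
For every vertex~$v$ in a pair of~$P'$, a fraction $1-O(\eps)$ of the hexagons through~$v$ is admissible.
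Indeed, both halves of a random hexagon through~$v$ are non-backtracking random walks of length~3.
So it meets~$W$ with probability~$O(\eps)$, and each of the other obstructions has probability~$O(1/n)$.
The \emph{inputs} of an admissible hexagon or of~$h_0$ are the pairs that contain its vertices in~$A$, and the \emph{outputs} are the pairs that contain its vertices in~$B$.

We define $\beta:=n^{-0.02}$, $K:=n^{-0.99}d$ and $t:=10^4$, and we let $J=O(\log n)$ be the least integer with $0.9^J\leq n^{-12}$.
We make the following independent choices.
\begin{itemize}
\item Each admissible hexagon is selected with probability $2\beta/(dn^2)$.
One of its outputs, chosen uniformly, is called \emph{loose}, and the other two are called \emph{bound}.
\item Each pair of~$P'$ gets at most one color $(j,i)$ with $1\leq j<J$ and $1\leq i<2t$, where every color has probability~$\beta$.
\item Each arc, i.e., each edge of~$G$, is \emph{marked} with probability~$n^{-0.97}$.
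\end{itemize}
Let $\cH$ be the set of selected hexagons whose six pairs meet no other selected hexagon.
Let $I$ be the set of their inputs and $D$ the set of their bound outputs.
Let $C_{j,i}$ be the set of pairs of color $(j,i)$ that meet no selected hexagon.
Finally, let $Y\subseteq V$ be the union of all pairs that have a color or meet a selected hexagon.
We claim that some outcome has the following properties.
\begin{enumerate}
\item[(i)] Every pair has $(1\pm O(\eps))K$ marked arcs to, and $(1\pm O(\eps))K$ marked arcs from, each of the sets~$C_{j,i}$ and~$I$.
It has $(2/3\pm O(\eps))K$ marked arcs from~$D$.
\item[(ii)] Every pair has at least $\beta d/2$ out-neighbors in~$I$, and at least $\beta d/4$ in-neighbors among the loose outputs of~$\cH$.
\item[(iii)] The set $Y$ is $n^{-0.01}$-sparse.
\item[(iv)] Every edge of~$M_n$ is opposite to only $o(n)$ edges that lie on a selected hexagon, or that are marked and have both ends in~$Y$.
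\end{enumerate}
Indeed, a pair of~$P'$ is an input, a bound output, or the loose output of some selected hexagon with probability $(1-O(\eps))\beta$ times $1$, $2/3$, or $1/3$, respectively.
It has one of these roles, or a given color, and then loses it through an overlap with probability~$O(\beta^2)$.
This gives the expectations in~(i) and~(ii).
A vertex lies in~$Y$ with probability $O(\beta\log n)$.
Two vertices from different pairs both do so with probability $O(\beta^2\log^2n)$, as any two vertices lie on at most $n^2$ common hexagons.
So the expectation in~(iv) is $O(\beta n+n^{0.99}\log^2n)$.

Talagrand's inequality applies directly to the counts in~(iii) and~(iv).
In~(i) and~(ii) we apply it separately to the count before overlaps are removed and to the number of losses.
For the latter, note that selecting one more hexagon removes at most six hexagons from~$\cH$.
Thus all requirements are local, which proves the claim.
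We fix such an outcome.
Our switches are $h_0$ and the hexagons of~$\cH$, and every pair contains at most one vertex of a switch.

\medskip
The \textbf{fifth step} is to connect the switches.
A \emph{link} is a directed path of pairs from an output to an input whose inner pairs meet no switch.
We give every hexagon of~$\cH$ independently a \emph{rank} $j\in\{1,\ldots,J+1\}$ with probability~$\lambda_j$, where $\lambda_{j+1}=0.9\lambda_j$ for $j<J$ and $\lambda_{J+1}=3\lambda_J$.
Thus $\lambda_1=1/10+o(1)$ and $\lambda_J=\Theta(n^{-12})$.
We write $\cH_j$, $I_j$ and~$D_j$ for the hexagons of rank~$j$, their inputs, and their bound outputs.

A \emph{test} is a function $\tau:\cH\to[0,n^{-30}]$ with total sum $\tau(\cH)=O(1)$.
By McDiarmid's inequality, it satisfies
\begin{equation}
\label{eq:test}
|\tau(\cH_j)-\lambda_j\tau(\cH)|\leq n^{-13}\quad\text{for all }j
\end{equation}
except with probability at most~$\eu^{-n}$.
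We will use three families of tests, none of which depends on the ranks.
Each test is supported on $n^{O(1)}$ hexagons, and each hexagon lies in $n^{O(1)}$ supports.
For the second and third family, this is because they are defined by walks of bounded length.
So by the local lemma and~(ii), we can fix the ranks such that all these tests satisfy~\eqref{eq:test}, and
\begin{enumerate}
\item[(v)] every pair has at least $\beta d/30$ out-neighbors in~$I_1$.
\end{enumerate}
For the first family, note that $|\cH|\geq\beta N/6$ by~(ii).
Partition~$\cH$ into groups of between $n^{30}$ and~$2n^{30}$ hexagons, and take $n^{-30}$ times the indicator function of each group.
These tests ensure that $|\cH_{J+1}|\geq2|\cH_J|+4$.

We first construct \emph{short links} from~$D_j$ to~$I_{j+1}$ for each $j<J$.
Let $X_0:=D$, $X_i:=C_{j,i}$ for $0<i<2t$, and $X_{2t}:=I$.
Let $S_i$ be the matrix with an entry~$1/K$ for every marked arc from~$X_{i-1}$ to~$X_i$, and with zeros elsewhere.
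By~(i), all row and column sums are $1\pm O(\eps)$, except that the column sums of~$S_1$ are $2/3\pm O(\eps)$.
For $p\in X_i$ we define
\[
\alpha(p):=\sum_{q\in D_j}(S_1\cdots S_i)(q,p),\qquad \alpha'(p):=\sum_{q\in I_{j+1}}(S_{i+1}\cdots S_{2t})(p,q).
\]
For $i\geq1$ we have $\alpha(p)\leq2/3+O(\eps)$ and $\alpha'(p)\leq1+O(\eps)$.
By Lemma~\ref{lem:spread}, a product of at least $t$ consecutive matrices~$S_i$ has entries at most~$n^{-33}$.
So for $i\geq t$, summing $(S_1\cdots S_i)(q,p)$ over the bound outputs~$q$ of a hexagon defines a test.
For $i\leq t$, so does summing $(S_{i+1}\cdots S_{2t})(p,q)$ over its inputs~$q$.
This is the second family, and \eqref{eq:test} yields
\[
\alpha(p)=(2/3\pm O(\eps))\lambda_j\quad\text{if }i\geq t,\qquad \alpha'(p)=(1\pm O(\eps))\lambda_{j+1}\quad\text{if }i\leq t.
\]
Send a flow of $K^{-2t}/\alpha'(p_0)$ along every path $(p_0,\ldots,p_{2t})$ of marked arcs with $p_i\in X_i$, $p_0\in D_j$ and $p_{2t}\in I_{j+1}$.
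Every pair of~$D_j$ emits one unit.
The flow into any other pair~$p$ is at most
\[
(1+O(\eps))\frac{\alpha(p)\alpha'(p)}{\lambda_{j+1}}\leq\frac{2/3}{0.9}+O(\eps)<1.
\]
By the integrality of flows with vertex capacities, there are disjoint links along marked arcs from all pairs of~$D_j$ to~$I_{j+1}$.
Links for different~$j$ use different colors, so they are disjoint as well.

The remaining switches are so rare that we can connect them by \emph{long links} through the reservoir, with prescribed ends.
Order $\cH_{J+1}$ arbitrarily, and assign the bound outputs of each of these hexagons, except the last, to two inputs of the next one.
Every hexagon of~$\cH_{J+1}$ still has an unused input.
So we can assign the pairs of~$D_J$ and the four outputs of~$h_0$ to distinct unused inputs in~$I_{J+1}$.
We refer to each output~$p$ together with its assigned input~$q$ as a \emph{request}.

Let $\mu_p$ be the uniform distribution on the out-neighbors of~$p$ in~$C$, and let $\nu_q$ be the uniform distribution on the in-neighbors of~$q$ in~$C$.
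Their values are at most $2/(\eps d)$, as $W$ is $\eps/2$-rich.
For every switch~$h$ we define a function on~$C$ by
\[
\psi_h:=\sum_{i=0}^{k-1}\Big(\sum_{p\text{ output of }h}\mu_pS^i+\sum_{q\text{ input of }h}S^i\nu_q\Big).
\]
We also regard a function on~$C$ as a function on~$V$, by giving both vertices of a pair its value and using~0 outside of~$W$.
We have $\|\psi_h\|_1=O(1)$.
As $S$ is doubly stochastic, (iii) shows that the sum of~$\psi_h$ over all switches is $o(1)$ everywhere.
By~\eqref{eq:mix} and Lemma~\ref{lem:spread}, evaluating $S^k\psi_h$, $\psi_hS^k$ or~$T^k\psi_h$ at any point therefore defines a test.
This is the third family.
Let $\psi$ be the sum of~$\psi_h$ over $h\in\{h_0\}\cup\cH_J\cup\cH_{J+1}$.
Then \eqref{eq:test} gives
\begin{equation}
\label{eq:psi}
\|\psi\|_\infty=o(1),\qquad \|S^k\psi\|_\infty,\ \|\psi S^k\|_\infty,\ \|T^k\psi\|_\infty\leq n^{-11}.
\end{equation}

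For each request $(p,q)$, we independently choose a walk $(p_0,\ldots,p_{2L})$ in~$C$ with probability proportional to $\mu_p(p_0)S(p_0,p_1)\cdots S(p_{2L-1},p_{2L})\nu_q(p_{2L})$.
By~\eqref{eq:mix}, the distribution of~$p_i$ is bounded pointwise by $2\mu_pS^i$ if $i\leq L$, and by $2S^{2L-i}\nu_q$ if $i\geq L$.
Summed over all requests, these bounds are at most $2n^{-11}$ for $k\leq i\leq2L-k$, by~\eqref{eq:psi}.
So the expected number of walks that visit a pair is bounded by the function $\Psi:=2\psi+5n^{-7}$.
Using \eqref{eq:psi} again, the expected number of other walks that meet the walk of a given request is at most
\[
\sum_{i=0}^{2L}\Ex\,\Psi(p_i)\leq2k\|\Psi\|_\infty+(2L+1)(4n^{-11}+5n^{-7})=o(1).
\]
By the local lemma with $m=2$, the walks are pairwise disjoint with positive probability, and we condition on this event.

Let $Q_r\subseteq V$ be the union of the pairs on the walk of request~$r$, and let $Q:=\bigcup_rQ_r$.
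Fix $v\in V$ and define $z_r:=n^6(T^k\one_{Q_r})(v)$.
We have $0\leq z_r\leq1$ by Lemma~\ref{lem:spread}.
Before conditioning, we have $\sum_r\Ex z_r\leq n^6\|T^k\Psi\|_\infty\leq6/n$.
Expanding the product $\prod_r(1+z_r)$, we see that its conditional expectation is at most $\prod_r(1+2\Ex z_r)\leq2$.
As $1+z_r\geq2^{z_r}$, the conditional probability of $\sum_rz_r>n^2$ is at most~$2^{1-n^2}$.
By a union bound over~$v$, we can fix disjoint walks with $\|T^k\one_Q\|_\infty\leq n^{-4}$.
Erasing closed subwalks and adding the ends~$p$ and~$q$ turns them into disjoint links, one for each request.

Let $R_1$ consist of the edges of~$G$ that form the arcs of the short links, together with one state of each switch.
Let $R_2$ consist of the edges that form the arcs of the long links.
These matchings satisfy the assumptions of Lemma~\ref{lem:delete}, and we use its notation $Z=Z_1\cup Z_2$.
Indeed, the union~$\widehat{Z}$ of all pairs that meet~$Z$ lies in $W\cup Y$, apart from 16 vertices, so even $\widehat{Z}$ is $2\eps$-sparse.
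The condition on~$R_1$ follows from~(iv), and the condition on~$R_2$ follows from $\one_{Z_2}\leq\one_Q+dT\one_Q$.
So $G-Z$ has a fractional perfect matching~$x$ with all weights $(1\pm O(\eps))/d$.
From~(iii) and the bound on~$T^k\one_{Z_2}$ we also get $|Z|=O(n^{-0.01}N)$.

\medskip
The \textbf{last step} is to match the vertices of $G-Z$ without closing a cycle.
We call the vertices and pairs outside of~$\widehat{Z}$ \emph{ordinary}, and the vertices of $\widehat{Z}\setminus Z$ \emph{terminals}.
Let $\cR$ be the set of perfect matchings~$R_0$ of $G-Z$ whose arcs form no directed cycle of ordinary pairs.
The partner of a terminal lies on a switch, so for $R_0\in\cR$ the union of $P$, $R_0$ and the edges of the links has no cycle.
Order the hexagons by rank, using the earlier order within~$\cH_{J+1}$.
The links then provide the paths required by Lemma~\ref{lem:switch}.
Hence every $R_0\in\cR$ extends to a perfect matching~$R$ of~$G$ for which $P\cup R$ is a single cycle, and distinct~$R_0$ give distinct~$R$.
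It remains to prove that $|\cR|\geq((1-\zeta)n/\eu)^N$.

For this we label the pairs randomly and allow only those arcs between ordinary pairs that increase the label.
Random partitions were used for a similar purpose by Alon~\cite{A88}.
For an ordinary vertex~$v$, let $s_v$ be the total $x$-weight of the edges from~$v$ to terminals.
The vertices $p^-$ for $p\in I_1$ and $p^+$ for loose outputs~$p$ of~$\cH$ are terminals.
So by~(ii) and~(v), the vertex~$v$ is adjacent in~$G$ to at least $\beta d/30$ terminals, and $s_v\geq\beta/40\geq4/g$ for $g:=2\lceil80/\beta\rceil$.

We choose the labels $\xi_p\in\{1,\ldots,g\}$ independently and uniformly.
Let $H$ be obtained from $G-Z$ by deleting all edges between ordinary vertices $a\in A$ and $b\in B$ with $\xi_a\geq\xi_b$.
Every perfect matching of~$H$ belongs to~$\cR$.
Consider the $g\times g$ matrix
\[
\omega(i,j):=g\cdot\one_{\{j=i+1\}}+\tfrac{2}{g-1}\cdot\one_{\{i<j\}}.
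\]
Its average entry is~1, and every row and column has average at most $1+2/g$.
For an ordinary vertex~$v$, let $m_v$ be the average of row~$\xi_v$ if $v\in A$, and of column~$\xi_v$ if $v\in B$.
Then $\rho_v:=(1-(1-s_v)m_v)/s_v$ satisfies $1/2\leq\rho_v\leq g$ and $\Ex\rho_v=1$.
For an edge~$ab$ of $G-Z$ with $a\in A$ we define
\[
y(ab):=x(ab)\cdot
\begin{cases}
\omega(\xi_a,\xi_b) & \text{if both ends are ordinary},\\
\rho_v & \text{if $v$ is the only ordinary end},\\
1 & \text{if both ends are terminals}.
\end{cases}
\]
These weights vanish outside of~$H$, and on~$H$ they lie between $1/(gd)$ and~$n^{-0.9}$.
For an ordinary vertex~$v$ we have $\Ex(y(v)\mid\xi_v)=(1-s_v)m_v+s_v\rho_v=1$, and for a terminal~$v$ we have $\Ex(y(v)\mid\xi_v)=x(v)=1$.

Let $W_0$ consist of the ordinary vertices of~$A$ with label at most~$g/2$ and the ordinary vertices of~$B$ with label more than~$g/2$.
We apply Lemma~\ref{lem:random}(a) to~$W_0$ and the sparse set~$\widehat{Z}$, and Lemma~\ref{lem:random}(b) to~$y$ and the set $V\setminus Z$.
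Thus with probability~$\eu^{-o(N)}$, the set~$W_0$ is $1/100$-rich and the defect of~$y$ is $n^{-1/4}$-small.
Consider such an outcome.
The graph $G[W_0]$ is a subgraph of~$H$, and it is $O(1)$-robust by Lemma~\ref{lem:rich}.
We use Lemma~\ref{lem:robust}(b) twice, adding first the terminals and then the other vertices, and we find that $H$ is $O(1/\beta)$-robust.
By Lemma~\ref{lem:robust}(a), changing the weights by $O(n^{-0.23}/d)=o(1/(gd))$ removes the defect.
So $H$ has a fractional perfect matching with weights at most $(1+o(1))y$, and this already shows that $\cR\neq\emptyset$.

By the theorem of Egorychev and Falikman~\cite{E81,F81}, the permanent of a doubly stochastic $r\times r$ matrix is at least $r!/r^r\geq\eu^{-r}$.
Applying this to the outcomes just considered and averaging over all labels gives
\[
\sum_{R_0\in\cR}\Ex\prod_{ab\in R_0}y(ab)\geq\eu^{-N-o(N)}.
\]
We bound each summand from above.
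There are at most $|Z|$ terminals, so the factors~$\rho_v$ contribute at most $g^{|Z|}=\eu^{o(N)}$.
The arcs of~$R_0$ between ordinary pairs form disjoint directed paths.
Averaging over the labels one at a time, starting at the end of each path, shows that the factors~$\omega$ contribute at most $(1+2/g)^N=\eu^{o(N)}$.
The $N-|Z|/2$ factors~$x(ab)$ contribute at most $((1+O(\eps))/d)^N\eu^{o(N)}$.
Therefore $|\cR|\geq((1-O(\eps))d/\eu)^N$, and Theorem~\ref{thm:pairing} follows.
\qed

\vspace{2mm}
We finish with the three counterexamples announced before the proof.

First, $M_2$ is the bipartite double cover of the Petersen graph.
Its perfect matchings correspond to the permutations of the ten vertices that map every vertex to a neighbor, and their cycle types are $(2,2,2,2,2)$, $(5,5)$ and~$(8,2)$.
Two of them can form a Hamilton cycle only if they have opposite signs.
So extending one of type $(8,2)$, with the 2-cycle~$uv$, requires a perfect matching of the Petersen graph that avoids~$uv$ and the edges of the 8-cycle.
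This is impossible, as both other neighbors of~$u$ would have to be matched to~$u$.

Second, for every $n\geq3$ some matching of~$M_n$ lies in a cycle factor but in no Hamilton cycle.
Partition~$V$ into $V_{00},V_{01},V_{10},V_{11}$ according to the first two bits.
Give weight~$2/d$ to the edges inside~$V_{00}$ and~$V_{11}$, weight~$2/n$ to those inside~$V_{10}$, weight $(2-4/d)/n$ to those inside~$V_{01}$, and weight~$4/d$ to those leaving~$V_{01}$.
These weights are at most~1 and sum to~2 at every vertex.
By the integrality of flows, there is a cycle factor without edges leaving~$V_{10}$.
Its edges of directions~1 and~2 all leave~$V_{01}$, so they form a matching.
By~\eqref{eq:quota}, any cycle factor containing this matching has no further edges of these directions, and hence it is disconnected.

Third, let $P$ be a pairing that contains~$E_1$.
By~\eqref{eq:quota}, every perfect matching~$R$ of~$M_n$ has an edge in common with~$P$, so $P\cup R$ is never a single cycle.

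\end{document}
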